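\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\EBR}{{\mathcal Q}}
\newcommand{\FF}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\YY}{\mathcal Y}
\newcommand{\II}{\mathcal I}
\newcommand{\Av}{\mathsf A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\aM}{\bar M}
\newcommand{\ame}{\bar g}
\newcommand{\anabla}{\bar\nabla}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}{Remark}[section]

\title[Breakdown of CMC foliations]{The second fundamental form and the
breakdown of constant mean curvature foliations}
\author{Claude}
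\date{Autonomous unpublished manuscript}
\allowdisplaybreaks[2]

\begin{document}
\begin{abstract}
A constant mean curvature foliation of a spatially compact vacuum spacetime is
shown to continue past any nonzero mean curvature up to which the $L^\infty$
norm of the second fundamental form is integrable in time. Nothing is assumed
about the lapse or the curvature. At a breakdown time this norm must also reach
the self--similar blowup rate along a sequence of leaves.
\end{abstract}
\maketitle

\section{Introduction}
Consider a smooth maximal globally hyperbolic vacuum (MGHV) spacetime
$(\aM,\ame)$ of dimension $3+1$ which contains a compact Cauchy surface of
constant mean curvature (CMC). According to the CMC conjecture, see
\cite{survey}, this surface belongs to a CMC foliation whose mean curvatures
fill the whole range permitted by the topology. In particular, the foliation
should never end at a finite nonzero mean curvature. This paper concerns what
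must happen if it does.

We write $\FF_I=\{M_t,\ t\in I\}$ for a CMC foliation, $(g,K)$ for the data
induced on its leaves, and $N$ for the lapse in the gauge $H=\tr K=t$. The
Bel--Robinson energy of a leaf is
$$
\EBR(t)=\int_{M_t}(|E|^2+|B|^2)\mu_g ,
$$
with $E,B$ the electric and magnetic parts of the Weyl tensor.

Anderson \cite{anderson:longtime} proved that the foliation continues while the
spacetime curvature is bounded. Andersson \cite{andersson} showed that if
$\EBR$ is unbounded near some $t_+<0$, then either $K$ is unbounded or the
spacetime integral of $|E|^2+|B|^2$ diverges. Klainerman and Rodnianski
\cite{KR} obtained continuation from $L^\infty$ bounds on $K$ and
$\nabla\log N$, and Wang \cite{wang} weakened their condition to
\begin{equation}\label{eq:wang}
\int_{t_0}^{t_+}\big(\|K\|_{L^\infty}+\|\nabla\log N\|_{L^\infty}\big)\,dt
<\infty .
\end{equation}
To our knowledge this is the strongest criterion of its kind. See
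\cite{parlongue,shao,VM} for related ones, which also involve $\nabla N$, and
\cite{KRS} for continuation of maximal foliations under $L^2$ curvature bounds.
The introduction of \cite{KR} raises the possibility of eliminating
$\nabla\log N$. Our main result does so at the scale invariant level of
(\ref{eq:wang}), and allows in addition a small nonintegrable term.

\begin{thm}\label{thm:main}
There is a universal constant $c>0$ with the following property. Let $\FF_I$ be
a CMC foliation in a spatially compact MGHV spacetime, where $I=(t_-,t_+)$ is
bounded and $0\notin[t_-,t_+]$, and let $t_0\in I$. If $\FF_I$ cannot be
continued past $t_+$, then
\begin{equation}\label{eq:main}
\int_{t_0}^{t_+}\Big\|N\Big(|K|-\frac{c\,t_+^2}{t_+-t}\Big)_+\Big\|_{L^\infty}
dt=\infty .
\end{equation}
In particular, both of the following hold:
\begin{enumerate}
\item $\int_{t_0}^{t_+}\|NK\|_{L^\infty}\,dt=\infty$,
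\item $\limsup_{t\nearrow t_+}\,(t_+-t)\|K(t)\|_{L^\infty}\geq c\,t_+^2$.
\end{enumerate}
The same is true at $t_-$, with time reversed.
\end{thm}

Since $N\leq 3/t^2$, point (1) gives $\int\|K\|_{L^\infty}dt=\infty$. The
theorem applies whenever $\EBR$ is unbounded, so the alternative in
\cite{andersson} concerning $K$ always occurs. The proof uses a quantitative
form of Wang's theorem, which we prove independently of \cite{KR,wang} and
without any analysis of null cones.

\begin{thm}\label{thm:log}
There is a universal constant $c_1>0$ such that, under the hypotheses of
Theorem \ref{thm:main}, for some $C_0<\infty$ and all $t\in[t_0,t_+)$,
$$
P(t):=\int_{t_0}^{t}\big(\|NK\|_{L^\infty}+\|\nabla N\|_{L^\infty}\big)\,ds
\ \geq\ c_1\log\frac{1}{t_+-t}-C_0 .
$$
\end{thm}

\begin{remark}
As $N\tr K$ is bounded, a time integrable upper bound for the eigenvalues of
$NK$ is enough for continuation, and so is a time integrable lower bound. For
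CMC foliations this gives a one--sided criterion of the type conjectured in
\cite{BGL}.
\end{remark}

\begin{remark}
The norm in (1) and the rate in (2) are critical for the scaling of the
Einstein equations. We claim no sharpness beyond this, and the CMC conjecture
is not settled here. We also do not know whether the logarithmic lower bound of
Theorem \ref{thm:log} remains true when $\nabla N$ is omitted.
\end{remark}

Here is an outline of the proofs. For Theorem \ref{thm:log} we use the
Bel--Robinson energy of $\anabla_TW$, as in \cite{AM:future,reiris}, where $W$
is the Weyl tensor and $T$ the unit normal. We subtract a cubic correction, in
the spirit of the normal form method \cite{shatah}. The only cubic error left
is quadratic in $B=-\curl K$, and an integration by parts controls it by
$\|K\|_{L^\infty}$.

For Theorem \ref{thm:main} we must then bound $\nabla N$. As in
\cite{andersson}, we do this by bounding a harmonic radius from below, using
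that the spacetime is nearly static at the blowup scale; the method goes back
to \cite{anderson:rigidity}. Our hypothesis only sees the metric in $C^0$, so
we use a $C^0$ harmonic radius, for which there is no compactness. Two weighted
estimates replace it. The Hamiltonian constraint bounds
$\int(|\partial g|^2+|K|^2)|y|^{-1}dy$ on each leaf. This is a local, weighted
version of Bartnik's mass estimate for nearly Euclidean metrics
\cite{bartnik}. The evolution equations bound
$\iint|\partial g|^2|y|^{-2}dy\,dt$. Since $\dv K=0$, the second bound is just
what is needed to control the motion of spatially harmonic coordinates, the
gauge of \cite{AM:elliptic}. Both estimates exploit the gain in Hardy type
inequalities under a divergence condition, cf.\ \cite{CM}.

\section{Preliminaries}
We identify the leaves with one manifold $M$ along the normal flow, so that
$\ame=-N^2dt^2+g$ and $\partial_t=NT$. The vacuum equations give
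\begin{subequations}\label{eq:ADM}
\begin{gather}
\partial_tg=-2NK,\qquad
\partial_tK=-\nabla^2N+N(\Ric+HK-2K^2),\label{eq:evol}\\
R=|K|^2-H^2,\qquad \dv K=0,\label{eq:constr}\\
-\Delta N+|K|^2N=\partial_tH .\label{eq:lapse}
\end{gather}
\end{subequations}
They keep their form under constant rescalings of $\ame$ and increasing
reparametrizations of $t$. When $H=t$, the maximum principle gives
$0<N\leq3/t^2$.

The substitution $(t,T,K)\mapsto(-t,-T,-K)$ exchanges the endpoints of $I$, so
we treat only $t_+$. Rescaling, and moving $t_0$ towards $t_+$, we assume
\begin{equation}\label{eq:norm}
|t_+|=1,\qquad N\leq4\ \text{ and }\ |H|\leq2\ \text{ on }[t_0,t_+).
\end{equation}
Put $\ell(t)=t_+-t$. Unless stated otherwise, $C$ and the constants in
$O(\cdot)$ are universal. We write $\|\cdot\|_p$ for the $L^p$ norm on a leaf,
and $H^k$ for the Sobolev spaces defined by $g$ and $\nabla$. Spacetime tensors
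are measured with $\ame+2T\otimes T$. The tensor $\pi=\anabla T$ satisfies
$N|\pi|\leq N|K|+|\nabla N|\leq P'$.

\subsection{The Bel--Robinson energy}
We refer to \cite[Chapters 4 and 7]{CK} and \cite{AM:future} for the following
facts. Expressions involving duals use a local orientation, whose choice plays
no role.

A Weyl field $U$ is a tensor with the algebraic symmetries of $W$. It is
determined by its electric and magnetic parts $E(U),B(U)$, which are symmetric
and traceless, and its Bel--Robinson tensor $Q$ has
$Q_{TTTT}=|E(U)|^2+|B(U)|^2$. We have
\begin{equation}\label{eq:gauss}
\frac{d}{dt}\int Q_{TTTT}\,\mu_g
=-\int N\big((\dv Q)_{TTT}+3Q_{\alpha\beta TT}\pi^{\alpha\beta}\big)\mu_g ,
\end{equation}
where $\dv Q$ is a universal bilinear expression in $U$ and
$\anabla^\alpha U_{\alpha\beta\gamma\delta}$, independent of orientation. The
Weyl tensor itself is divergence free, and
\begin{equation}\label{eq:EB}
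E=\Ric+HK-K^2,\qquad B=-\curl K .
\end{equation}
Let $E',B'$ be the electric and magnetic parts of the Weyl field $\anabla_TW$.
The Bianchi identities imply
\begin{equation}\label{eq:bianchi}
|\dv E|+|\dv B|+|\curl E|+|\curl B|\leq C(|E'|+|B'|+|K||W|).
\end{equation}
The derivatives of $W$ along a leaf are $O(|\nabla E|+|\nabla B|+|K||W|)$.
Finally, a symmetric traceless tensor $A$ on a closed 3--manifold satisfies
\begin{equation}\label{eq:hodge}
\int\Big(|\nabla A|^2+3\Ric\cdot A^2-\tfrac12R|A|^2\Big)
=\int\Big(|\curl A|^2+\tfrac32|\dv A|^2\Big).
\end{equation}

\subsection{The harmonic radius}
Let $D_r\subset\RR^3$ be the open ball of radius $r$ about $0$. An
\emph{$\eta$--chart of radius $r$ at $x$} is a diffeomorphism $y$ from a
neighborhood of $x$ in a leaf onto $D_r$, with $y(x)=0$ and
$|g_{ab}-\delta_{ab}|\leq\eta$ in operator norm. Put
$\fg^{ab}=\sqrt{\det g}\,g^{ab}$. The chart is \emph{harmonic} if
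$\Delta y^a=0$, in which case $\partial_a\fg^{ab}=0$ and
$\Delta=g^{ab}\partial_a\partial_b$.

We always take $\eta$ below a small universal constant. In a harmonic
$\eta$--chart of radius 1,
\begin{equation}\label{eq:C1}
\|v\|_{C^{1,1/2}(D_{1/2})}\leq
C\big(\|\Delta v\|_{L^\infty(D_1)}+\|v\|_{L^2(D_1)}\big).
\end{equation}
This follows from local boundedness \cite[Thm.~8.17]{GT} and the interior
$W^{2,6}$ estimate \cite[Thm.~9.11]{GT}, whose proof needs only small
oscillation of the coefficients.

The Dirichlet Green function $G$ of a uniformly elliptic divergence form
operator on a ball satisfies $0\leq G(y,z)\leq C|y-z|^{-1}$, with a matching
lower bound in the interior \cite{LSW}. In a harmonic chart, (\ref{eq:C1}) adds
the interior bound $|\partial_yG|\leq C|y-z|^{-2}$. Splitting $v$ into a Green
potential and a harmonic function, we get for $|y|\leq1/2$ and
$0\leq\alpha\leq1$,
\begin{equation}\label{eq:pot}
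|v(y)-v(0)|\leq C|y|^\alpha\Big(\max_{q\in\{0,y\}}
\int_{D_1}\frac{|\Delta v|}{|z-q|^{1+\alpha}}\,dz+\|v\|_{L^2(D_1)}\Big).
\end{equation}

In any $\eta$--chart, harmonic or not, suppose that $v$ vanishes on the boundary
of a ball and $\partial_a(\fg^{ab}\partial_bv)=\partial_af^a$ inside. By
perturbation from the Euclidean case \cite{meyers}, on this ball
\begin{equation}\label{eq:meyers}
\|\partial v\|_{L^p}\leq C\|f\|_{L^p},\qquad 6/5\leq p\leq3 .
\end{equation}

A small universal $\epsilon>0$ will be fixed in Section \ref{sec:time}. The
\emph{harmonic radius} $r_h(t,x)$ is the supremum of the radii of harmonic
$\epsilon$--charts of $g(t)$ at $x$. By smoothness it has a positive lower
bound on compact subsets of $I\times M$.

\section{Proof of Theorem \protect{\ref{thm:log}}}
In this section $\CC$ denotes any quantity of the form $C_0e^{CP(t)}$, where
$C$ is universal and $C_0$ depends only on the data at $t_0$. We shall prove
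\begin{equation}\label{eq:poly}
\|K(t)\|_\infty+\|\nabla N(t)\|_\infty\leq\CC .
\end{equation}

By (\ref{eq:evol}), $e^{-2P}g(t_0)\leq g(t)\leq e^{2P}g(t_0)$. So the volume is
at most $\CC$, and the scalar Sobolev inequalities, applied to the norm of a
tensor $\Psi$, give
$$
\|\Psi\|_6\leq\CC(\|\nabla\Psi\|_2+\|\Psi\|_2),\qquad
\|\Psi\|_\infty\leq\CC(\|\nabla\Psi\|_6+\|\Psi\|_6).
$$
Equation (\ref{eq:gauss}) with $U=W$ gives $\EBR\leq\CC$. Apply
(\ref{eq:hodge}) to the traceless part $\hat K$ of $K$. Using
(\ref{eq:constr}), (\ref{eq:EB}) and $\tr\hat K^4=\frac12|\hat K|^4$, we find
$$
\int(|\nabla K|^2+|\hat K|^4)\leq
C\int(|B|^2+|E||\hat K|^2+|\hat K|^3+|\hat K|^2).
$$
This yields the known bounds (cf.\ \cite{KR,reiris})
\begin{equation}\label{eq:low}
\|W\|_2+\|K\|_{H^1}+\|K\|_6+\|\Ric\|_2\leq\CC .
\end{equation}

\subsection{The corrected energy}
Let
$$
\EBR_1=\int(|E'|^2+|B'|^2),\qquad \YY=\int(|\nabla E|^2+|\nabla B|^2).
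$$
From (\ref{eq:low}) and $\|W\|_4^2\leq\|W\|_2^{1/2}\|W\|_6^{3/2}$ we get
\begin{equation}\label{eq:cubic}
\int(|\Ric|+|K|^2+|W|)\,|W|^2\leq\CC(1+\YY^{3/4}).
\end{equation}
Combine this with (\ref{eq:bianchi}), (\ref{eq:hodge}) and Young's inequality.
The result is
\begin{equation}\label{eq:ell}
\YY+\|\anabla W\|_2^2+\|W\|_3^3\leq C\EBR_1+\CC .
\end{equation}
It is important that the coefficient of $\EBR_1$ is universal.

Commuting derivatives shows that the divergence of $\anabla_TW$ equals
$O(|\pi||\anabla W|)$ plus a universal contraction of $T\otimes W\otimes W$.
By (\ref{eq:gauss}),
$$
\EBR_1'=\int N\mathcal R+O\big(P'\|\anabla W\|_2^2\big),
$$
where $\mathcal R$ is a universal polynomial, quadratic in $(E,B)$ and linear
in $(E',B')$, which is invariant under the group $O(3)$ fixing $T$. Up to a
factor, the only $SO(3)$ invariant trilinear form on symmetric traceless
matrices is $\tr(A_1A_2A_3)$, since the spin 2 representation occurs once in
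its tensor square. This form is totally symmetric. The spatial reflection
$-\mathrm{id}$ fixes the electric part of a Weyl field and reverses the
magnetic part. Hence, with universal constants $a_i$,
$$
\mathcal R=a_1\tr(E^2E')+a_2\tr(EBB')+a_3\tr(B^2E').
$$
Define
$$
\Phi=\frac{a_1}{3}\tr E^3+\frac{a_2}{2}\tr(EB^2),\qquad
\EE=\EBR_1-\int\Phi\,\mu_g .
$$
Then $\mathcal R-T(\Phi)=(a_3-a_2/2)\tr(B^2E')+O(|\pi||W|^3)$, so that
\begin{equation}\label{eq:dE}
|\EE'|\leq CP'\big(\|\anabla W\|_2^2+\|W\|_3^3\big)
+C\big\|N|B|^2\big\|_2\|E'\|_2 .
\end{equation}
To estimate the last term, use (\ref{eq:EB}) and integrate by parts:
\begin{align*}
\int N^2|B|^4&=-\int K\cdot\curl(N^2|B|^2B)\\
&\leq C\|NK\|_\infty\int\big(N|B|^2|\nabla B|+|\nabla N||B|^3\big).
\end{align*}
By Cauchy--Schwarz, $\|N|B|^2\|_2\leq CP'(\YY+\|W\|_3^3)^{1/2}$. Thus
(\ref{eq:dE}) and (\ref{eq:ell}) give $\EE'\leq CP'(\EBR_1+\CC)$. By
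(\ref{eq:cubic}) and (\ref{eq:ell}), $|\int\Phi|\leq\frac12\EBR_1+\CC$, and
hence $\EBR_1\leq2\EE+\CC$. Integrating $\EE'\leq CP'(\EE+\CC)$, we obtain
$\EE\leq\CC$. Therefore
\begin{equation}\label{eq:high}
\YY+\|\anabla W\|_2+\|\Ric\|_3\leq\CC .
\end{equation}

\subsection{Pointwise bounds and continuation}
For a tensor $\Psi$ on a leaf, integration by parts gives
$$
\|\nabla^2\Psi\|_2^2\leq2\|\Delta\Psi\|_2^2
+C\int\big(|\Ric||\nabla\Psi|^2+|\Ric|^2|\Psi|^2\big),
$$
with $C$ depending on the rank. The integral is at most
$$
\|\Ric\|_2\|\nabla\Psi\|_2^{1/2}\|\nabla\Psi\|_6^{3/2}
+\|\Ric\|_3^2\|\Psi\|_6^2 .
$$
Since $\|\nabla\Psi\|_2^2\leq\|\Psi\|_2\|\Delta\Psi\|_2$, it follows that
\begin{equation}\label{eq:H2}
\|\Psi\|_\infty+\|\Psi\|_{H^2}\leq\CC(\|\Delta\Psi\|_2+\|\Psi\|_2).
\end{equation}
Apply this successively to $K$, $N$ and $\nabla N$. For $K$, the Codazzi
equation and $\dv K=0$ give $|\Delta K|\leq C(|\nabla B|+|\Ric||K|)$. For $N$
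use (\ref{eq:lapse}), and for $\nabla N$ use
$\Delta\nabla N=\nabla(|K|^2N)+\Ric(\nabla N)$. This proves (\ref{eq:poly}).

Suppose that $P$ is bounded. Then so are $\EBR$, $\EBR_1$ and the distortion of
$g(t)$, and it is known that the foliation then continues, cf.\
\cite{reiris,anderson:longtime}. We recall the argument. The tensor
$\Box\anabla^kW$ is a sum of contractions of $\anabla^iW\otimes\anabla^jW$ with
$i+j=k$. For $k\geq1$ the energy inequality for the wave equation gives, with
constants depending on $k$ and $\sup P$,
$$
\frac{d}{dt}\|\anabla^{k+1}W\|_2\lesssim\|\anabla^{k+1}W\|_2
+\sum_{i+j=k,\ i\leq j}\|\anabla^iW\|_3\|\anabla^jW\|_6 .
$$
Here $i\leq k-1$. If the derivatives of order at most $k$ are bounded in $L^2$,
the right side is therefore $\lesssim1+\|\anabla^{k+1}W\|_2$. By induction from
(\ref{eq:high}), all $\anabla^kW$ are bounded in $L^2$, and hence in
$L^\infty$.

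Next, if $K$ is bounded in the algebra $H^k$, $k\geq2$, then so are $E$, $B$
and $\Ric$, and (\ref{eq:H2}) for $\nabla^{k-1}K$ bounds $K$ in $H^{k+1}$. The
lapse is treated in the same way. All spatial derivatives of $K$, $\Ric$, $N$
are thus bounded. By (\ref{eq:ADM}) and $|K|^2\geq H^2/3$, the metric $\ame$
extends smoothly to $[t_0,t_+]\times M$. Attach a future development of the
data at $t_+$. The result embeds in $\aM$ by maximality, and since
$-\Delta+|K|^2$ is invertible, the implicit function theorem continues the
foliation past $t_+$.

This is excluded by hypothesis, so $P(t)\to\infty$. By (\ref{eq:poly}) we have
$P'\leq C_0e^{CP}$, that is, $-(e^{-CP})'\leq CC_0$. Integration over
$[t,t_+)$ gives $e^{-CP(t)}\leq CC_0\,\ell(t)$, which proves Theorem
\ref{thm:log}. \qed

\section{Proof of Theorem \protect{\ref{thm:main}}}
We first estimate the lapse in terms of $K$ and $r_h$. We then show that the
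evolution improves the regularity of $g$ in harmonic charts, and deduce a lower
bound for $r_h$.

\subsection{Estimates on a leaf}
The point of the first lemma is that $12/25<1/2$.

\begin{lemma}\label{lem:hardy}
Every $V\in C_c^\infty(\RR^3;\RR^3)$ satisfies
$$
\int\frac{\partial_aV^b\,\partial_bV^a}{|y|}\,dy\leq
\frac{12}{25}\int\frac{|\partial V|^2}{|y|}\,dy
+C\int\frac{(\dv V)^2}{|y|}\,dy .
$$
\end{lemma}

\begin{proof}
Let $A=\partial V$, $\omega=y/|y|$, and let $A_S$ be the $2\times2$ block of
$A$ tangent to the spheres about $0$. The cofactor matrix of $A$ is divergence
free, so $\int\cof A\cdot\partial\omega=0$. Since
$\partial\omega=(\mathrm{id}-\omega\otimes\omega)/|y|$, this says
$\int|y|^{-1}\tr\cof A=\int|y|^{-1}\det A_S$. As
$\tr A^2=(\tr A)^2-2\tr\cof A$, we get
\begin{equation}\label{eq:null}
\int\frac{\tr A^2}{|y|}=\int\frac{(\dv V)^2-2\det A_S}{|y|}.
\end{equation}

We estimate $q=-2\int\det A_S$ on each sphere, by scaling on the unit sphere.
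Until the last paragraph, derivatives and $L^2$ norms refer to $S^2$. Write
$V=p\,\omega+\xi$ with $\xi$ tangential. Then $A_S=\nabla\xi+p\,\mathrm{id}$.
Put $\tau=\tr A_S$, and let $Z=\nabla p-\xi$ be the normal component of the
tangential derivative of $V$. The Bochner formula gives
$2\int\det\nabla\xi=\|\xi\|^2$, and therefore
$$
q=\|\nabla p\|^2-2\|p\|^2-\|Z\|^2,\qquad (\Delta+2)p=\tau+\dv Z .
$$
Let $p'$ be the projection of $p$ to the spherical harmonics of degree at least
2, and $S=\|\nabla p'\|^2-2\|p'\|^2$. Then $q\leq S-\|Z\|^2$, while
$\|p'\|^2\leq S/4$ and $\|\nabla p'\|^2\leq3S/2$. Hence
$$
S=\int(\nabla p'\cdot Z-p'\tau)\leq
\big(\tfrac74S\big)^{1/2}\big(\|\tau\|^2+\|Z\|^2\big)^{1/2}.
$$
So $q\leq\frac74\|\tau\|^2+\frac34\|Z\|^2$, and in particular
$\frac87q\leq2\|\tau\|^2+\|Z\|^2$. From $-2\det A_S=\tr A_S^2-\tau^2$ we also
have $q\leq\|A_S\|^2-\|\tau\|^2$. Adding these two inequalities,
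$$
q\leq\tfrac7{15}\big(\|A_S\|^2+\|Z\|^2+\|\tau\|^2\big).
$$

Now $\tau=\dv V-A(\omega,\omega)$, and $A_S$, $Z$, $A(\omega,\omega)$ are
distinct blocks of $A$. Thus
$|A_S|^2+|Z|^2+\tau^2\leq\frac{36}{35}|A|^2+C(\dv V)^2$, and (\ref{eq:null})
completes the proof.
\end{proof}

\begin{lemma}\label{lem:kato}
In a harmonic $\eta$--chart of radius $r$ with $r^2H^2\leq\eta$,
$$
\sup_{q\in D_{r/2}}\int_{D_{r/2}}\frac{|\partial g|^2+|K|^2}{|y-q|}\,dy
\leq C\eta .
$$
\end{lemma}

\begin{proof}
By translation, scaling and covering it is enough to take $r=1$, $q=0$, and to
integrate over $D_{1/4}$. Let $h=g-\delta$ and $\nu=\log\sqrt{\det g}$. Since
$g^{ab}\Gamma^c_{ab}=0$, the scalar curvature is
$R=-\Delta\nu+g^{ab}\Gamma^c_{ad}\Gamma^d_{bc}$. Expanding the Christoffel
symbols gives
$$
-\Delta\nu=R+\mathcal B+O(\eta|\partial g|^2),\qquad
\mathcal B=\tfrac14|\partial h|^2-\tfrac12\partial_dh_{ac}\,\partial_ch_{ad}.
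$$
The gauge condition also gives
$\partial_ch_{ac}=\partial_a\nu+O(\eta|\partial g|)$.

Let $\chi$ be a cutoff supported in $D_{1/2}$ and equal to 1 on $D_{1/4}$.
Apply Lemma \ref{lem:hardy} to each row of $\chi h$, noting that
$\frac14-\frac12\cdot\frac{12}{25}=\frac1{100}$. The terms containing
$\partial\chi$ are $O(\eta\int\chi|\partial g|+\eta^2)$. So for a universal
$C_*$ and small $\eta$,
\begin{equation}\label{eq:coercive}
\int\frac{\chi^2}{|y|}\big(\mathcal B+C_*|\partial\nu|^2\big)\geq
\frac1{200}\int\frac{\chi^2}{|y|}|\partial g|^2-C\eta .
\end{equation}
Let $\mathcal L=\partial_a\fg^{ab}\partial_b$ and
$\varphi=\nu-\frac12C_*\nu^2$. Then $\varphi=O(\eta)$, and by
(\ref{eq:constr}),
\begin{equation}\label{eq:super}
-\mathcal L\varphi\geq\tfrac12|K|^2-2H^2+\mathcal B+C_*|\partial\nu|^2
-C\eta|\partial g|^2 .
\end{equation}

Extend $\fg$ by $\delta$ outside $D_1$, and let $G$ be the decaying solution of
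$-\mathcal LG=\delta_0$ on $\RR^3$. We claim that $4\pi|y|G(y)\to1$ as
$\eta\to0$, uniformly in $y$ and in the coefficients. By scaling, it suffices
to consider $|y|=1$ and a sequence of measurable coefficients tending uniformly
to $\delta$. The bound $G\leq C/|y|$, Caccioppoli's inequality and De Giorgi's
theorem give a subsequence converging weakly in $W^{1,4/3}_{loc}$ and locally
uniformly away from $0$. The limit is a decaying fundamental solution of the
Euclidean Laplacian, which proves the claim.

Integrate (\ref{eq:super}) against $\chi^2G$. The left side gives
$$
\varphi(0)-\int\varphi\,\fg^{ab}\big(2\partial_aG\,\partial_b\chi^2
+G\,\partial_a\partial_b\chi^2\big)=O(\eta).
$$
On the right side, replacing $G$ by $1/(4\pi|y|)$ in the terms quadratic in
$\partial g$ causes an error $o(1)\int\chi^2|\partial g|^2/|y|$ as $\eta\to0$.
The lemma now follows from (\ref{eq:coercive}).
\end{proof}

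\begin{lemma}\label{lem:lapse}
In a chart at $x$ as in Lemma \ref{lem:kato}, with $N_0=N(x)$,
\begin{subequations}
\begin{gather}
|N(y)-N_0|\leq CN_0(\eta+|y|/r)\quad\text{on }D_{r/8},\label{eq:Na}\\
\int_{D_{r/8}}\frac{|\nabla N|^2}{|y|}\,dy\leq CN_0^2,\label{eq:Nb}\\
|\nabla N|(x)\leq C\Big(\sup_{D_r}N|K|+\frac{N_0}{r}\Big).\label{eq:Nc}
\end{gather}
\end{subequations}
\end{lemma}

\begin{proof}
Take $r=1$, and let $f>0$ be the constant on the right of (\ref{eq:lapse}).
Solve $\Delta\zeta=|K|^2\zeta$ in $D_{1/2}$ with boundary value 1. The maximum
principle, the Green function bound and Lemma \ref{lem:kato} give
$1-C\eta\leq\zeta\leq1$. The function $w=N/\zeta$ satisfies the uniformly
elliptic equation $-\dv(\zeta^2\nabla w)=f\zeta$. Write $w=w_1+fw_2$, where
$w_1>0$ solves the homogeneous equation and $w_2$ vanishes on the boundary. On
$D_{1/4}$, Moser's Harnack inequality applies to $w_1$, and the Green function
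bounds give $C^{-1}\leq w_2\leq C$. Hence
$$
f\leq CN_0,\qquad C^{-1}N_0\leq N\leq CN_0\quad\text{on }D_{1/4}.
$$

On $D_{1/4}$, the Green potential $v$ of $|K|^2N$ is $O(\eta N_0)$, and
$\Delta(N+v)=-f$. Applying (\ref{eq:C1}) to $N+v$ gives (\ref{eq:Na}).
Integrating $\Delta N^2\geq2|\nabla N|^2-2fN$ against the Green function of
$D_{1/4}$ with pole at $0$ gives (\ref{eq:Nb}). Finally, (\ref{eq:Nc}) follows
from (\ref{eq:C1}), rescaled to the ball of radius
$(4+\sup_{D_{1/4}}|K|)^{-1}$.
\end{proof}

\subsection{Estimates in time}\label{sec:time}
In the next proposition $\ame$ has been rescaled and $t$ reparametrized, so
that $H$ need not equal $t$. The constants do not depend on $\epsilon$.

\begin{prop}\label{prop:mod}
The following holds if $\epsilon$ is sufficiently small. Let $x\in M$, and let
$\kappa(t)$ be the supremum of $|K|$ on the $g(t)$--ball of radius $100$ about
$x$. Suppose that for $-1\leq t\leq0$ we have $N(t,x)=1$, $H^2\leq\epsilon^3$
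and $r_h(t,\cdot)>1/\epsilon$, and that
$$
\int_{-1}^0\kappa\,dt\leq\sigma\leq\epsilon .
$$
Then $g(0)$ has a harmonic $C\epsilon$--chart $z$ of radius $1$ at $x$ in which
$$
|g^{ab}(z)-g^{ab}(0)|\leq C\big(|z|^{1/2}+\sigma^{1/2}\big).
$$
\end{prop}

\begin{proof}
\emph{Step 1: a family of harmonic charts.} By (\ref{eq:Na}), $N=1+O(\epsilon)$
on the balls of radius 100. Take an $\epsilon$--chart $y$ of radius 50 for
$g(0)$ at $x$, and keep it independent of $t$. By (\ref{eq:evol}) and
continuity, for all $t\in[-1,0]$ its domain lies within distance 60 of $x$ and
it is a $C\epsilon$--chart for $g(t)$. On $\Omega=\{|y|<10\}$ solve
$$
\Delta_{g(t)}u^a=0,\qquad u^a=y^a\ \text{ on }\partial\Omega .
$$
The solution is smooth in $t$, and $\|u-y\|_{W^{1,3}(\Omega)}\leq C\epsilon$ by
(\ref{eq:meyers}).

Fix $t$, and let $y'$ be a harmonic $\epsilon$--chart of radius $1/\epsilon$
for $g(t)$ at $x$. Both $y$ and $y'$ compute distances between points of
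$\Omega$ up to $O(\epsilon)$. By polarization, after an orthogonal change of
$y'$ we have $y'=y+O(\epsilon)$ on $\Omega$. So the harmonic map $u-y'$ is
$O(\epsilon)$ in $L^2(\Omega)$, and by (\ref{eq:C1}) it is $O(\epsilon)$ in
$C^1$ on $\{|y'|\leq8\}$. Consequently, for each $p\in M$ with $|y(p)|\leq1$,
$$
z=u-u(t,p)
$$
defines a harmonic $C\epsilon$--chart of radius 5 for $g(t)$ at $p$.

Fix such a $p$. From now on $D_s$ and $\partial$ refer to $z$, while
$\partial_t$ is still taken at a fixed point of $M$. The functions
$$
\gamma^{ab}=\langle\nabla u^a,\nabla u^b\rangle,\qquad
k^{ab}=K(\nabla u^a,\nabla u^b),\qquad X^a=\partial_tu^a
$$
do not depend on $p$. Note that $\gamma$ is the inverse metric in the chart
$z$, and $|\nabla^2u|\leq C|\partial\gamma|$. Put $\lambda=1+\kappa$. Lemmas
\ref{lem:kato} and \ref{lem:lapse} give $\|K\|_{L^2(\Omega)}\leq C$, as well as
$|K|+|\nabla N|\leq C\lambda$ on $D_1$, and
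\begin{equation}\label{eq:kato}
\sup_{q\in D_1}\int_{D_1}
\frac{|\partial\gamma|^2+|K|^2+|\nabla N|^2}{|z-q|}\,dz\leq C .
\end{equation}
Splitting the integral at $|z-q|=1/\kappa$, we deduce
\begin{equation}\label{eq:Kbeta}
\sup_{q\in D_1}\int_{D_1}\frac{|K|^2}{|z-q|^{1+\beta}}\,dz\leq C\kappa^\beta,
\qquad \beta\in\{1,\tfrac32\}.
\end{equation}

\emph{Step 2: the motion of the charts.} Differentiate $\Delta u=0$ in time.
Using $\dv K=0$ and $\nabla H=0$, we get
\begin{equation}\label{eq:X}
\begin{split}
-\Delta X^a&=\dv\big(N(2K-Hg)\nabla u^a\big)\\
&=2NK\cdot\nabla^2u^a+(2K-Hg)(\nabla N,\nabla u^a),
\end{split}
\end{equation}
and $X=0$ on $\partial\Omega$. The first line, (\ref{eq:meyers}) with $p=6/5$
and the Sobolev inequality give
\begin{equation}\label{eq:XL2}
\|X\|_{L^2(\Omega)}\leq C\|K\|_{L^2(\Omega)}\|\nabla u\|_{L^3(\Omega)}
\leq C\min(1,\kappa).
\end{equation}
The second line gives
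\begin{equation}\label{eq:DX}
|\Delta X|\leq C|K|(|\partial\gamma|+|\nabla N|)\quad\text{on }D_1 .
\end{equation}
Let $Y=\partial_tz=X-X(t,p)$ and $m(s)=\min(1,\lambda s)^{3/4}$. Apply
(\ref{eq:pot}) with $\alpha=0$ and $\alpha=3/4$, and use Cauchy--Schwarz with
(\ref{eq:kato}) and (\ref{eq:Kbeta}). This yields
$$
|Y|\leq Cm(|z|)\quad\text{on }D_{1/2}.
$$
For $s\leq1/4$, Caccioppoli's inequality for (\ref{eq:X}) reads
$$
\int_{D_s}|\nabla X|^2\leq C\int_{D_{2s}}\big(s^{-2}|Y|^2+|K|^2\big).
$$
Define
$$
\Theta=|K|+|\nabla N|+|\nabla X|+m(|z|)\big(|z|^{-1}+|\partial\gamma|\big).
$$
The preceding bounds show that $\int_{D_s}\Theta^2\leq Cs\,m(s)^2$ for
$s\leq1/4$. Summing over dyadic $s$,
\begin{equation}\label{eq:Theta}
\int_{D_{1/4}}\frac{\Theta^2}{|z|^2}\,dz\leq C\lambda .
\end{equation}

\emph{Step 3: the spacetime estimate.} Let $\chi$ be a radial cutoff supported
in $D_{1/4}$ and equal to 1 on $D_{1/8}$. Put $w=\chi^2|z|^{-2}$ and
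$\II_p(t)=\int w|\partial\gamma|^2dz$. We claim that
\begin{equation}\label{eq:st}
\int_{-1}^0\II_p\,dt\leq C .
\end{equation}
The Bochner formula gives
$\Ric(\nabla u^a,\nabla u^b)=\frac12\Delta\gamma^{ab}+O(|\partial\gamma|^2)$.
So on $D_{1/4}$ the equations (\ref{eq:evol}) become
\begin{subequations}
\begin{align}
\partial_t\gamma^{ab}&=2Nk^{ab}+\langle\nabla X^a,\nabla u^b\rangle
+\langle\nabla u^a,\nabla X^b\rangle,\label{eq:dgamma}\\
\partial_tk^{ab}&=\dv J^{ab}+O(|\partial\gamma|^2+\Theta^2),\label{eq:dk}
\end{align}
\end{subequations}
where
$J^{ab}=\frac12N\nabla\gamma^{ab}-\langle\nabla N,\nabla u^b\rangle\nabla u^a$.
In coordinates,
\begin{equation}\label{eq:J}
\sqrt{\det g}\,J^{ab}=\tfrac12\partial\gamma^{ab}
+O(\epsilon|\partial\gamma|+\Theta).
\end{equation}
Let $\Av$ denote averaging over the spheres $|z|=\mathrm{const}$. We test
(\ref{eq:dk}) with
$$
\psi=w\phi,\qquad \phi=\gamma-\Av\gamma .
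$$
Since $\phi$ and $Y$ vanish at $z=0$, at each time $\psi$ and $\partial_t\psi$
are $O(|z|^{-1})$ and $\partial\psi$ is $O(|z|^{-2})$. The origin therefore
contributes no boundary terms below. We have $|\phi|\leq C\epsilon$, and on
each sphere the Poincar\'e inequality gives
\begin{equation}\label{eq:poincare}
\Av|\phi|^2\leq\tfrac12|z|^2\Av|\partial\phi|^2 .
\end{equation}

Consider first the main term. The Euclidean Laplacian of $w$ is at most
$2w|z|^{-2}+C$. As $\psi$ has mean zero on spheres, (\ref{eq:poincare}) gives
$$
\int\partial\psi\cdot\partial\gamma=\int\partial\psi\cdot\partial\phi
\geq\int w\Big(|\partial\phi|^2-\frac{|\phi|^2}{|z|^2}\Big)-C
\geq\frac12\int w|\partial\phi|^2-C .
$$
The gauge condition recovers the spherical mean. It reads
$\partial_a\gamma^{ab}-\frac12\partial_b\tr\gamma=O(\epsilon|\partial\gamma|)$.
If the matrix $S$ is the radial derivative of $\Av\gamma$, then
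$$
\big(S-\tfrac12(\tr S)\,\mathrm{id}\big)\frac{z}{|z|}
=O(|\partial\phi|+\epsilon|\partial\gamma|).
$$
The map $S\mapsto S-\frac12(\tr S)\,\mathrm{id}$ is invertible in dimension 3.
Squaring and averaging, we get
$\Av|\partial\gamma|^2\leq C\Av|\partial\phi|^2$ for small $\epsilon$. Hence
\begin{equation}\label{eq:mainterm}
\int\partial\psi\cdot\partial\gamma\geq C^{-1}\II_p-C .
\end{equation}

We turn to the error terms. By (\ref{eq:poincare}), (\ref{eq:Theta}) and
Cauchy--Schwarz,
\begin{align*}
\int|\partial\psi|(\epsilon|\partial\gamma|+\Theta)
&\leq C(\II_p^{1/2}+1)(\epsilon\II_p^{1/2}+\lambda^{1/2}),\\
\int|\psi|(|\partial\gamma|^2+\Theta^2)&\leq C\epsilon\II_p+C\lambda .
\end{align*}
The time derivative at fixed $z$ is $\partial_t-Y\cdot\partial$, so
$$
\partial_t\Av\gamma=\Av(\partial_t\gamma-Y\cdot\partial\gamma)
+Y\cdot\partial\Av\gamma,\qquad \partial_tw=Y\cdot\partial w .
$$
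With (\ref{eq:dgamma}) and the bound on $Y$, this gives
$|\partial_t\psi|\leq C|z|^{-2}(\Theta+\Av\Theta)$. Thus
$\int|k||\partial_t\psi|\leq C\lambda$. The contribution of
$\partial_t\mu_g=-NH\mu_g$ obeys the same bound, since $|H|\leq\sqrt3|K|$.

Combining these estimates with (\ref{eq:dk}), (\ref{eq:J}) and
(\ref{eq:mainterm}), we obtain for small $\epsilon$
$$
\frac{d}{dt}\int\psi\cdot k\,\mu_g\leq-C^{-1}\II_p+C\lambda .
$$
By (\ref{eq:poincare}) and (\ref{eq:kato}),
$$
\Big|\int\psi\cdot k\,\mu_g\Big|^2\leq
C\int_{D_{1/4}}\frac{|\phi|^2}{|z|^3}\int_{D_{1/4}}\frac{|K|^2}{|z|}\leq C .
$$
Since $\int_{-1}^0\lambda\,dt\leq2$, the claim (\ref{eq:st}) follows.

\emph{Step 4: the modulus of continuity.} Apply (\ref{eq:pot}) to $X$ on
$D_{1/8}$, with $\alpha=1$, and let the two points coalesce. By
(\ref{eq:Kbeta}), (\ref{eq:XL2}), (\ref{eq:DX}) and (\ref{eq:Theta}),
$$
|\nabla X|(t,p)\leq
C\int_{D_{1/8}}\frac{|K|(|\partial\gamma|+|\nabla N|)}{|z|^2}+C\kappa
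\leq C\kappa^{1/2}(\II_p+\lambda)^{1/2}.
$$
Now (\ref{eq:dgamma}) and (\ref{eq:st}) give
\begin{equation}\label{eq:frozen}
\int_{-1}^0|\partial_t\gamma|(t,p)\,dt\leq C\sigma^{1/2}.
\end{equation}

Suppose that $d=|y(p)|\leq1/100$. At each time, $p$ and $x$ lie in a
$u$--coordinate ball $D$ of radius $2d$. For $q\in\{p,x\}$, the value
$\gamma(t,q)$ differs from the mean of $\gamma$ over $D$ by at most
$$
C\int_D\frac{|\partial\gamma|}{|u-u(q)|^2}\,du\leq Cd^{1/2}\II_q(t)^{1/2},
$$
see \cite[Lemma 7.16]{GT}. By (\ref{eq:st}) there is a time at which
$\II_p+\II_x\leq C$, and at that time
$|\gamma(t,p)-\gamma(t,x)|\leq Cd^{1/2}$. Using (\ref{eq:frozen}) at $p$ and at
$x$,
$$
|\gamma(0,p)-\gamma(0,x)|\leq C(d^{1/2}+\sigma^{1/2}).
$$
For points farther from $x$ the required estimate is trivial. The chart
$u(0,\cdot)-u(0,x)$ therefore has the stated properties.
\end{proof}

\subsection{The blowup}
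We now fix $\epsilon$ so small that Proposition \ref{prop:mod} holds and
(\ref{eq:C1}) applies in the charts it provides. From here on, constants may
depend on $\epsilon$. We return to the gauge $H=t$ and the normalization
(\ref{eq:norm}).

\begin{prop}\label{prop:radius}
For each $\Lambda\geq1$ there is $c(\Lambda)>0$ with the following property.
Suppose that
\begin{equation}\label{eq:hyp}
N|K|\leq F(t)+\frac{cN}{\ell(t)}\quad\text{on }[t_0,t_+)\times M,
\end{equation}
where $F\geq0$ is integrable and $0<c\leq c(\Lambda)$. Then
$r_h(t,\cdot)\geq\Lambda\ell(t)$ for all $t$ sufficiently close to $t_+$.
\end{prop}

\begin{proof}
Let $\theta\leq\epsilon/20$ be a positive universal constant, to be chosen
below, and put $\sigma=(2+\Lambda)c$. We take $c$ so small that
$\sigma\leq\epsilon$. Choose $t_1<t_2<t_3$ in $[t_0,t_+)$ with
$\int_{t_1}^{t_+}F\leq c$ and $\ell(t_3)=\theta^2\ell(t_2)$. Define
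$$
r(t)=\min\big(a\,\ell(t)^{1/2},\ \Lambda\ell(t)\big),
$$
where $a>0$ is so small that
\begin{equation}\label{eq:a}
4r(t_1)^2\leq\epsilon,\qquad
r(t_1)\leq\min_{x\in M}\int_{t_1}^{t_2}N(t,x)\,dt,
\end{equation}
and $r_h\geq2r$ on $[t_1,t_3]\times M$. It suffices to show that $r_h\geq r$ on
$[t_1,t_+)\times M$.

If this fails, then for some $t^*<t_+$ the infimum $b$ of $r_h/r$ over
$[t_1,t^*]\times M$ lies in $(0,1)$. Put $\rho=br/2$. This is a decreasing
function, and $r_h>\rho$ on $[t_1,t^*]\times M$. We shall show that
$r_h\geq4\rho=2br$ there, contradicting the definition of $b$. For $t\leq t_3$
this is already known.

\emph{Regularity at scale $\rho$.} Let $t\in[t_2,t^*]$ and $x\in M$. By
(\ref{eq:a}) there is $t'\in[t_1,t)$ with
$\int_{t'}^tN(s,x)\,ds=\epsilon\rho(t)$. For $s\in[t',t]$ we have
$r_h(s,\cdot)>\rho(t)$ and $H^2\rho(t)^2\leq\epsilon$. So (\ref{eq:Na}) gives
$N(s,x)\leq2N$ on the $g(s)$--ball of radius $100\epsilon\rho(t)$ about $x$.
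With the supremum taken over this ball, (\ref{eq:hyp}) yields
$$
\int_{t'}^tN(s,x)\sup|K|\,ds\leq2c+\frac{c\,\epsilon\rho(t)}{\ell(t)}
\leq\sigma .
$$
Take $\epsilon\rho(t)$ as the unit of length, and proper time at $x$ as the time
parameter. Then Proposition \ref{prop:mod} applies. Scaling back, $g(t)$ has a
harmonic chart $z$ of radius $\epsilon\rho(t)$ at $x$ with
\begin{equation}\label{eq:mod}
|g^{ab}(z)-g^{ab}(0)|\leq C\big((|z|/\rho(t))^{1/2}+\sigma^{1/2}\big).
\end{equation}

\emph{Flatness at scale $10\rho$.} Now fix $t\in[t_3,t^*]$ and $x\in M$. Define
$t''\geq t_2$ by $\ell(t'')=\theta^{-2}\ell(t)$, so that
$\rho(t'')\geq\rho(t)/\theta$. Restrict the chart (\ref{eq:mod}) at $(t'',x)$
to $|z|<20\rho(t)$, and make a linear change of coordinates so that
$g(t'')=\delta$ at $x$. By (\ref{eq:hyp}),
$$
\int_{t''}^t\|NK\|_\infty\,ds\leq c+8c\log(1/\theta).
$$
Transporting the chart to time $t$, we get an $\eta$--chart $y$ of radius
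$10\rho(t)$ for $g(t)$ at $x$, where
$$
\eta=C\big(\theta^{1/2}+\sigma^{1/2}+c\log(1/\theta)\big),
$$
provided this number is small.

\emph{A larger harmonic chart.} Rescale so that $\rho(t)=1$. Solve
$\Delta_{g(t)}v^a=0$ on $\{|y|<9\}$ with boundary values $y^a$. The maximum
principle and (\ref{eq:meyers}) give $|v|\leq9$ and
$\|v-y\|_{W^{1,2}}\leq C\eta$. So the matrix
$S^{ab}=\langle\nabla v^a,\nabla v^b\rangle$ satisfies
$\|S-\delta\|_{L^1}\leq C\eta$.

Let $|y(p)|\leq8$. In the chart (\ref{eq:mod}) at $(t,p)$, the estimate
(\ref{eq:C1}) bounds $v$ in $C^{1,1/2}$. Since
$S^{ab}=g^{cd}\partial_cv^a\partial_dv^b$, the oscillation of $S$ on the ball
of radius $s\leq\epsilon/4$ about $p$ is at most $C(s^{1/2}+\sigma^{1/2})$. The
oscillation of $v-y$ there is at most $Cs$. Averaging over this ball,
$$
|S(p)-\delta|+|v(p)-y(p)|\leq C\big(s^{1/2}+\sigma^{1/2}+\eta s^{-3}\big).
$$
Choose first $s$, then $\theta$, and then $c(\Lambda)$, so that the right side
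is at most $\epsilon/2$.

It follows that $v$ is a proper local diffeomorphism from
$\{|y|<8,\ |v|<6\}$ to $D_6$, and hence a covering. It maps the component
containing $x$ diffeomorphically onto $D_6$. Thus $v-v(x)$ restricts to a
harmonic $\epsilon$--chart of radius 4 at $x$. This shows that
$r_h(t,x)\geq4\rho(t)$, the desired contradiction.
\end{proof}

We can now finish the proof. Suppose that the integral in (\ref{eq:main}) is
finite for some $c\leq\min(c(\Lambda),1/\Lambda)$. Then (\ref{eq:hyp}) holds
with $F$ equal to the integrand. By Proposition \ref{prop:radius}, and
(\ref{eq:Nc}) with $r=\Lambda\ell/2$, we have for $t$ near $t_+$
$$
\|\nabla N\|_\infty\leq C\|NK\|_\infty+\frac{C}{\Lambda\ell}.
$$
Hence $P'\leq C_2F+C_2/(\Lambda\ell)$ with $C_2$ universal, and so
$P-(C_2/\Lambda)\log(1/\ell)$ is bounded above. Fix $\Lambda>\max(1,C_2/c_1)$.
This contradicts Theorem \ref{thm:log}, and proves Theorem \ref{thm:main} with
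$c=\min(c(\Lambda),1/\Lambda)$. \qed

\end{document}
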